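\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\cl}{cl}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}\newcommand{\EE}{\mathbb E}
\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}\newcommand{\z}{\mathbf z}
\newcommand{\w}{\mathbf w}\newcommand{\h}{\mathbf h}\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}\newcommand{\bj}{\mathbf j}
\newcommand{\eps}{\varepsilon}

\title{Diophantine Equations in Semiprimes with $1.93^d$ Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
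Let $F$ be an integral form of large degree $d$ satisfying the usual local conditions. We prove that $F(x_1,\ldots,x_n)=0$ has infinitely many solutions in which every coordinate is a product of exactly two primes, provided the singular locus of $F$ has codimension at least $1.93^d$. S. Yamagishi required codimension greater than $8(2d-1)4^d$. We also obtain an asymptotic formula for the number of solutions of a prescribed shape.
\end{abstract}

\section{Introduction}

Let $F\in\ZZ[x_1,\ldots,x_n]$ be a form of degree $d>1$. This paper concerns solutions of
\begin{equation}\label{main}
F(\x)=0
\end{equation}
whose coordinates are semiprimes, that is, products of two primes which may be equal. Let $V_F^*=\{\x\in\mathbb C^n:\nabla F(\x)=\mathbf 0\}$, and let $\codim V_F^*=n-\dim V_F^*$. We work under the following assumptions.

\medskip\noindent\textbf{Local conditions ($\star$).} The form $F$ has a non-singular zero in $(0,1)^n$, and for each prime $p$ it has a non-singular zero in $(\ZZ_p^\times)^n$.
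\medskip

B. Cook and \'A. Magyar \cite{CM} proved that ($\star$) gives solutions in primes when $\codim V_F^*$ exceeds a bound of tower type in $d$. In the range $\codim V_F^*>(d-1)2^d$ of Birch's theorem \cite{B}, \'A. Magyar and T. Titichetrakun \cite{MT} found solutions whose coordinates have at most $384n^{3/2}d(d+1)$ prime factors; see also \cite{SS}. The result which we improve is due to S. Yamagishi.

\begin{thm}[{\cite[Theorem 1.3]{Y}}]\label{old}
If $F$ satisfies $(\star)$ and $\codim V_F^*>8(2d-1)4^d$, then \eqref{main} has infinitely many solutions in semiprimes.
\end{thm}

A prime solution multiplied by $2$ is a semiprime solution, so later work on primes bears on this problem too. Yamagishi \cite{Y2} obtained prime solutions with codimension of order $d^54^d$. For non-singular $F$, J. Liu and L. Zhao \cite{LZ} showed that $n\ge16d^24^d$ suffices, and Y. Diao and Yamagishi \cite{DY} recently reached $n\geq 24d^42^d$. For solutions in unrestricted integers, Diao and L. Wurzinger \cite{DW} replaced Birch's condition by $\codim V_F^*\ge2^{d+1}-3$. For large $d$, our main result requires exponentially less than each of these bounds.

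\begin{thm}\label{new}
There is an absolute constant $d_0$ with the following property. If $d\ge d_0$, the form $F$ satisfies $(\star)$, and
$$\codim V_F^*\ge1.93^d,$$
then \eqref{main} has infinitely many solutions in semiprimes. For all $d>1$ the same conclusion holds under $(\star)$ when $\codim V_F^*\ge C\cdot1.93^d$, where $C$ is absolute.
\end{thm}

This follows from an asymptotic formula, Theorem \ref{asymp}, which also allows inhomogeneous polynomials. One expects a bound polynomial in $d$ to suffice, even for prime solutions. We prove neither a subexponential bound nor a result for primes. The constant $d_0$ is very large, and we claim no improvement in small degrees.

We keep from \cite{Y} the substitution $x_i=y_iz_i$, the removal of weights by the Cauchy--Schwarz inequality, and a bound for the resulting singular locus. The proof then has two parts. The first uses the dilated differencing of Diao and Wurzinger \cite{DW}, a form of the $q$-analogue of van der Corput's method, together with their idea of bounding an exceptional set by a second moment. We stop after about $0.9485d$ differences. This leaves a small set of frequencies, near fractions whose denominators have a large prime factor.

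The second part treats these frequencies. Following the methods of Mordell and Vinogradov, we average over a grid of dimension about $0.208d$ and take a very high moment. The weights are removed only afterwards, which allows nearly square root cancellation on the grid in spite of them. Tuples of points concentrated on subvarieties would dominate this moment. We eliminate them by a decomposition in the spirit of the broad--narrow argument of J. Bourgain and L. Guth \cite{BG}, using bounded degree closures as in Z. Nie and A. Y. Wang \cite{NW}.

Section \ref{prelim} states the asymptotic formula and collects algebraic lemmas. Sections \ref{minor} and \ref{major} deal with the minor and major arcs, and Section \ref{final} deduces Theorem \ref{new}.

We write $e(x)=e^{2\pi ix}$, $[X]=\ZZ\cap[1,X]$ and $\y\circ\z=(y_1z_1,\ldots,y_nz_n)$. The symbol $\EE$ denotes an average over a finite set. For a vector, $|\cdot|$ is the maximum norm and $\|\cdot\|$ is the distance to the nearest integer vector. Finally, $\partial_\h$ is the derivative in the direction $\h$, and $\Delta_\h g(\y)=g(\y+\h)-g(\y)$.

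\section{Preliminaries}\label{prelim}

Let $f\in\ZZ[x_1,\ldots,x_n]$ have degree $d$ and leading form $F$. Fix $0<\delta\le10^{-5}$, and put $P=N^{1-\delta}$ and $Z=N^\delta$. Let $\Lambda^*(\y)$ be $\prod_i\log y_i$ if every $y_i$ is prime, and $0$ otherwise. Define
$$\mathcal N(f;N)=\sum_{\substack{\y\in[P]^n,\ \z\in[Z]^n\\ f(\y\circ\z)=0}}\Lambda^*(\y)\Lambda^*(\z).$$

\begin{thm}\label{asymp}
Suppose that $d\ge d_0$ and $\codim V_F^*\ge10^{-5}\delta^{-1}1.93^d$. There is a constant $\sigma_f$ such that, for every $c>0$,
$$\mathcal N(f;N)=\sigma_fN^{n-d}+O\big(N^{n-d}(\log N)^{-c}\big).$$
We have $\sigma_f>0$ if $F$ has a non-singular zero in $(0,1)^n$ and $f$ has a non-singular zero in $(\ZZ_p^\times)^n$ for every $p$.
\end{thm}

From now on $d$ exceeds a large absolute constant, and $N$ is large in terms of $f$ and $\delta$. Implied constants may depend on $f$, $\delta$, $c$ and the arbitrarily small number $\eps>0$. In particular, any function of $d$ is $O(1)$. Write $Z=P^\eta$ and put
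$$T=P/Z^2,\quad \kappa=\lceil\tfrac12\codim V_F^*\rceil,\quad m=\lfloor0.208d\rfloor,\quad b=\lceil d/1000\rceil,\quad J=d-m,\quad M=\binom dm.$$
Thus $M$ is the number of monomials of degree at most $J$ in $m$ variables. The binary entropy of $0.208$ is $0.7376\ldots$, so
\begin{equation}\label{sizes}
\eta\le2\cdot10^{-5},\qquad \eta\kappa\ge10^{-6}\,1.93^d,\qquad M\le2^{0.738d},\qquad 2^{0.9485}<1.93.
\end{equation}

We use three standard facts. The codimension of an affine cone is at least the codimension, inside any linear subspace, of its intersection with that subspace. A fixed system of equations over $\ZZ$ defines a set of the same dimension modulo all large primes as over $\mathbb C$. Lastly, a variety modulo $p$ of codimension at least $r$, defined in bounded degree, contains a proportion $O(\min(p,X)^{-r})$ of the integer points in a cube of side $X$.

For $\w=(\z,\z')$ put
$$g_\w(\y)=f(\y\circ\z)-f(\y\circ\z'),\qquad G_\w(\y)=F(\y\circ\z)-F(\y\circ\z').$$
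Derivatives and differences of these polynomials are always taken in $\y$. If $L$ is a matrix with columns $\bv_1,\ldots,\bv_m$ and $\theta$ is a form in $m$ variables, let $\theta(\partial_L)=\theta(\partial_{\bv_1},\ldots,\partial_{\bv_m})$.

\begin{lem}\label{rank}
\textup{(i)} For $0\le k\le d-2$, the equations $\nabla\partial_{\h_1}\cdots\partial_{\h_k}G_\w(\y)=\mathbf0$ define a set of codimension at least $\kappa$ in the variables $(\w,\h_1,\ldots,\h_k,\y)$.

\textup{(ii)} There is an integral $n\times m$ matrix $L$ with the following property. If $p$ is large and $\theta\neq0$ is a form over $\FF_p$ of degree $1\le l\le J$, then
\begin{equation}\label{theta}
\nabla\partial_{\h_1}\cdots\partial_{\h_{d-l-1}}\theta(\partial_L)G_\w=\mathbf0
\end{equation}
defines a set of codimension at least $\kappa-M$ in $(\w,\h_1,\ldots,\h_{d-l-1})$ over $\overline{\FF}_p$.
\end{lem}

\begin{proof}
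By \cite[Theorem 5.1]{Y}, the set of $(\y,\z)$ with $\nabla_\y F(\y\circ\z)=\mathbf0$ has codimension at least $\frac12\codim V_F^*$. Part (i) follows on intersecting with the subspace $\z'=\mathbf0$, $\h_1=\cdots=\h_k=\y$.

For (ii), first fix a non-zero complex form $\theta$ and regard $L$ as a variable. Choose $\boldsymbol\xi$ with $\theta(\boldsymbol\xi)\ne0$. On the subspace $\bv_j=\xi_j\y$, $\h_i=\y$, the system \eqref{theta} is equivalent to $\nabla G_\w(\y)=\mathbf0$. Hence it has codimension at least $\kappa$ in $(L,\w,\h)$. The set where \eqref{theta} holds for some $\theta\ne0$ of degree $l$ therefore has codimension at least $\kappa-M$. Since \eqref{theta} is linear in $\theta$, this set is cut out in every characteristic by the same minors. Its fibre over a general $L$ has codimension at least $\kappa-M$. Choose an integral $L$ which is general for every $l$, and reduce modulo large primes.
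\end{proof}

The next lemma is a weak but uniform version of the familiar lower bound, codimension over degree, for a log canonical threshold. The proof uses Vandermonde determinants, as in the theory of transfinite diameter.

\begin{lem}\label{volume}
Give the variables $u_1,\ldots,u_r$ positive integer weights $w_i$. Let $\Psi_1,\ldots,\Psi_n\in\ZZ[\bu]$ be weighted homogeneous of degree $D$, with common zero set of codimension at least $\kappa$. Let $\mathcal B$ be a fixed real cube or $\ZZ_p^r$. Suppose that each $\psi_i-\Psi_i$ is a real, respectively $p$-adic, polynomial of weighted degree less than $D$. Then for $0<\lambda\le1$,
$$\meas\{\bu\in\mathcal B:|\psi_i(\bu)|\le\lambda\ (1\le i\le n)\}\ll\lambda^{\kappa/(2D)},$$
uniformly in $p$ and in the $\psi_i-\Psi_i$.
\end{lem}

\begin{proof}
Call the set $E$. We may assume that $\meas E\ge\lambda^\kappa$. Fix a large integer $\mu$, and let $n_\mu$ be the number of monomials of weighted degree at most $\mu$. For $n_\mu$ points of $E$, let $\mathcal V$ be the absolute value of the determinant obtained by evaluating these monomials at the points.

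General integral linear combinations $\Phi_1,\ldots,\Phi_\kappa$ of the $\Psi_i$ form a regular sequence. So $\QQ[\bu]$ is free over $\QQ[\Phi_1,\ldots,\Phi_\kappa]$, with a basis of monomials $\bu^{\mathbf c}$. The products $\boldsymbol\Phi^{\mathbf a}\bu^{\mathbf c}$ of weighted degree at most $\mu$ have a fixed non-zero integer as their determinant with respect to the monomials. By block triangularity, this determinant is unchanged when each $\Phi_j$ is replaced by the same combination of the $\psi_i$. Exactly $n_{\mu-lD}$ of the products have $a_j\ge l$. Hence
\begin{equation}\label{vand}
\mathcal V\ll\lambda^{\kappa\sum_{l\ge1}n_{\mu-lD}}.
\end{equation}

Now apply dyadic pigeonholing to the fibres of $E$, one coordinate at a time from last to first. We obtain $\rho_1,\ldots,\rho_r\ll1$ with $\prod\rho_i\gg(\log(2/\lambda))^{-r}\meas E$ and the following property. There is a set of $u_1$ of measure at least $\rho_1$, for each of these a set of $u_2$ of measure at least $\rho_2$, and so on, and all the resulting points lie in $E$. A set of measure $\rho$ contains $\mu+1$ points at mutual distance $\gg\rho$. Thus there are points $\bu(\bj)\in E$, for $\bj\in\{0,\ldots,\mu\}^r$, whose $i$th coordinate $u_i(j_1,\ldots,j_i)$ changes by $\gg\rho_i$ when $j_i$ alone is changed.

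Use the points with $\sum w_ij_i\le\mu$, and replace $\bu^\bj$ by
$$\prod_{i=1}^r\ \prod_{0\le j<j_i}\big(u_i-u_i(j_1,\ldots,j_{i-1},j)\big).$$
This change of basis is unitriangular, and the new evaluation matrix is triangular in the lexicographic order. Since $\sum_\bj j_i=\sum_{l\ge1}n_{\mu-lw_i}\le\Sigma:=\sum_{l\ge1}n_{\mu-l}$, we get $\mathcal V\gg(\prod\rho_i)^\Sigma$. The exponent in \eqref{vand} is asymptotic to $\kappa\Sigma/D$ as $\mu\to\infty$. For large $\mu$ we conclude that $\prod\rho_i\ll\lambda^{2\kappa/(3D)}$, which suffices.
\end{proof}

Let $\Omega=[T]^m$, with coordinates $t_1,\ldots,t_m$.

\begin{lem}\label{expand}
Let $p>T$ be prime, and let $V$ be a space of functions $\Omega\to\FF_p$ with $\dim V\le2^d$. Suppose that every non-zero element of $V$ is non-zero at more than $T^b$ points. Then $V^+=V+t_1V+\cdots+t_mV$ satisfies $\dim V^+\ge(1+2^{-1000})\dim V$.
\end{lem}

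\begin{proof}
Consider the multiplication map from $\FF_p[\bt]\otimes V$ to functions on $\Omega$. Let $\mathcal M$ be the quotient of $\FF_p[\bt]\otimes V$ by the submodule generated by the elements of degree at most $1$ in the kernel. We may regard $V\subseteq V^+$ as subspaces of $\mathcal M$.

The module $\mathcal M$ has a presentation of bounded size and degree. By Hermann's bound for syzygies \cite{H}, the annihilator of any non-zero $v\in V$ is generated in degree $O(1)$, uniformly in $p$. Its zero set contains the support of $v$, and so has dimension at least $b$, since otherwise it would contain only $O(T^{b-1})$ points of $\Omega$. Consequently there is a set $I$ of $b$ coordinates such that no non-zero element of $\FF_p[\bt_I]$ annihilates $v$.

List the sets of $b$ coordinates as $I_1,\ldots,I_r$. Put $\mathcal M_0=\mathcal M$, and let $\mathcal M_i$ be the $\FF_p[\bt_{I_i}]$-torsion submodule of $\mathcal M_{i-1}$. We have shown that $V\cap\mathcal M_r=0$. If $V_i$ is the image of $V\cap\mathcal M_{i-1}$ in $\mathcal M_{i-1}/\mathcal M_i$, then
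$$\dim V=\sum_i\dim V_i,\qquad \dim V^+\ge\sum_i\dim\Big(V_i+\sum_{j\in I_i}t_jV_i\Big).$$
The $\FF_p[\bt_{I_i}]$-module generated by $V_i$ is torsion-free, so it embeds in a free module. Take leading monomials there. In each summand the leading monomials of $V_i$ form a set $\Gamma\subset\ZZ_{\ge0}^b$ with $|\Gamma|\le2^d$. By the Loomis--Whitney inequality, some coordinate projection of $\Gamma$ to $\ZZ^{b-1}$ has at least $|\Gamma|^{1-1/b}\ge2^{-1000}|\Gamma|$ points. Multiplication by the omitted variable produces at least that many new leading monomials. Summing gives the result.
\end{proof}

\begin{lem}\label{isolated}
Let $\Theta(\bu)=\mathbf0$ be a system of $O(1)$ equations of degree at most $d$, in $O(1)$ variables, over $\ZZ/p^\nu\ZZ$, where $1\le\nu\le d$. Consider those solutions $\bu$ at which every vector $\bv$ in the kernel of the Jacobian $\Theta'(\bu)$ satisfies $p\mid v_1$. Among these solutions, $u_1$ takes $O(1)$ values modulo $p$, uniformly in $p$ and $\Theta$.
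\end{lem}

\begin{proof}
Otherwise take a sequence of counterexamples with $\nu$ and the size of the system fixed. Then $p\to\infty$. An ultraproduct of the rings $\ZZ/p^\nu\ZZ$ is a local ring of length $\nu$, with principal maximal ideal and residue field $\FF$ of characteristic $0$. By Cohen's structure theorem it is $\FF[\pi]/(\pi^\nu)$. Over this ring we obtain a system with a set $\Sigma$ of solutions, each having the stated kernel property, on which $u_1\bmod\pi$ takes infinitely many values.

Expand in powers of $\pi$ to regard $\Sigma$ as a subset of an affine space over $\FF$. The function $u_1\bmod\pi$ is non-constant on some irreducible component of the Zariski closure of $\Sigma$. As the characteristic is $0$, its differential is non-zero at some smooth point $\bu\in\Sigma$ of that component. Hence there is a tangent vector $\bv$ with $\pi\nmid v_1$ and $\Theta'(\bu)\bv=\mathbf0$. This is a contradiction.
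\end{proof}

\section{The minor arcs estimate}\label{minor}

Let $\lambda_1$ and $\lambda_2$ be arbitrary complex functions of modulus at most $1$, supported on $[P]^n$ and $[Z]^n$ respectively. Put
$$S(\alpha)=N^{-n}\sum_{\y,\z}\lambda_1(\y)\lambda_2(\z)e(\alpha f(\y\circ\z)).$$
All estimates in this section are uniform in $\lambda_1$ and $\lambda_2$. The \emph{height} of a representation $\alpha=a/q+\beta$ with $\gcd(a,q)=1$ is $q(1+N^d|\beta|)$. Let $\mathfrak M(Q)\subseteq\RR/\ZZ$ be the set of points with a representation of height at most $Q$, and let $\mathfrak m(Q)$ be its complement. Then $\meas\mathfrak M(Q)\le2Q^2N^{-d}$. We put
$$Q_1=P^{0.1032d}.$$

\subsection{Dilated differencing}

Let $|A|\le1$ be supported on $[-2P,2P]^n$, let $\phi(\y,\z)$ be real, and put $\phi_\w(\y)=\phi(\y,\z)-\phi(\y,\z')$. For integers $1\le r_1,\ldots,r_k\le P/Z$ write $\Delta=\Delta_{r_1\h_1}\cdots\Delta_{r_k\h_k}$. Then
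\begin{equation}\label{vdc}
\Big|N^{-n}\sum_{\y,\z}A(\y)\lambda_2(\z)e(\phi(\y,\z))\Big|^{2^{k+1}}\ll\EE_{\w,\h}\Big|P^{-n}\sum_\y W(\y/P)e(\Delta\phi_\w(\y))\Big|,
\end{equation}
where $\w\in[Z]^{2n}$ and $|\h_i|\le Z$. Here $W$ is smooth and depends on the shifts, but its support and each of its derivatives are uniformly bounded.

To prove \eqref{vdc} for $k=0$, apply Cauchy--Schwarz in $\y$ and insert a smooth majorant. Each further step is the inequality of \cite[Lemma 2.2]{DW}: average the inner sum over the translations $\y\mapsto\y+r_i\bu$ with $\bu\in[Z]^n$, and apply Cauchy--Schwarz again.

Put $B_k=N^d(Z/P)^k=Z^{d+k}P^{d-k}$.

\begin{lem}\label{dilate}
Let $0\le k\le d-2$, and let $r_1,\ldots,r_k$ be as above. Suppose that $\alpha r_1\cdots r_k=a/s+\gamma$, where $\gcd(a,s)=1$ and $\tau:=|\gamma|B_k\le Z$. Suppose also that either $s\le Z$, or $s$ is a prime not exceeding $T$. Then
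$$|S(\alpha)|^{2^{k+1}}\ll\max\{\min(s,Z),\tau\}^{-\kappa/(20d)}.$$
\end{lem}

\begin{proof}
The polynomial $g=\Delta g_\w/(r_1\cdots r_k)$ in $(\w,\h,\y)$ has integer coefficients. Give $\y$ weight $2$, and give $\w$ and $\h$ weight $1$. The part of $g$ of highest weight is then $\partial_{\h_1}\cdots\partial_{\h_k}G_\w$, and its weighted degree is at most $3d$. We have $g=B_k\tilde g(\w/Z,\h/Z,\y/P)$, where $\tilde g$ has bounded coefficients and the same part of highest weight. By Lemma \ref{rank}(i), Lemma \ref{volume} applies to $\nabla g$ and to $\nabla\tilde g$, with exponent $\kappa/(6d)$.

Since $s(1+\tau)\ll P/Z$, Poisson summation evaluates the normalized inner sum in \eqref{vdc} as $\Sigma_sI+O(Z^{-\kappa})$, where
$$\Sigma_s=\EE_{\y\bmod s}\,e(ag(\y)/s),\qquad I=\int W(\bu)e(\pm\tau\tilde g(\bu))\,d\bu.$$
Both factors are $O(1)$, so it suffices to bound the average of each.

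Suppose $\tau\ge1$. We cut off smoothly where $|\nabla\tilde g|\le\tau^{-1/3}$ and integrate by parts elsewhere, gaining $\tau^{-1/3}$ each time. This gives
$$|I|\ll\meas\{|\bu|\ll1:|\nabla\tilde g(\bu)|\le2\tau^{-1/3}\}+\tau^{-\kappa}.$$
As $1/Z\le\tau^{-1/3}$, the average over $\w$ and $\h$ can be replaced by an integral, at the cost of enlarging the constant $2$. Thus $\EE|I|\ll\tau^{-\kappa/(18d)}$.

Next let $s=p$ be a large prime. The estimate of Deligne and Katz \cite[Theorem 4]{K} states that a normalized complete exponential sum modulo $p$ is $O(p^{-r/2})$, if the gradient of the leading form of its phase vanishes in codimension at least $r$. By Lemma \ref{rank}(i) and semicontinuity of fibre dimension, we may take $r=\kappa/2$ unless $(\w,\h)$ lies on the reduction of a fixed variety of codimension at least $\kappa/2$. Hence $\EE|\Sigma_p|\ll\min(p,Z)^{-\kappa/4}$.

If $s\le Z$, the average of $|\Sigma_s|$ is bounded by a constant times the average over all $\w,\h$ modulo $s$. The latter factors over the prime powers $p^\nu\,\|\,s$. The factors with $\nu=1$ are $O(p^{-\kappa/4})$, as above. For $\nu\ge2$, write $\y=\y_0+p^{\lceil\nu/2\rceil}\y_1$ and sum over $\y_1$. This bounds the factor by the proportion of $(\w,\h,\y)$ with $p^{\lfloor\nu/2\rfloor}\mid\nabla g$, which is $O(p^{-\nu\kappa/(18d)})$. The product of the implied constants is $O(s^\eps)$, and the lemma follows.
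\end{proof}

We shall twice use the following observation. Suppose that $q'$ has no prime factor exceeding $T$, and that $\beta$ is real. By merging factors as long as possible, we can write $q'$ as a product of at most $2\log_Tq'+1$ integers in $[T]$. Append $\lceil\log_T(1+N^d|\beta|)\rceil$ factors equal to $1$. This gives
\begin{equation}\label{kill}
q'=r_1\cdots r_k,\qquad r_i\le T,\qquad q'|\beta|B_k\le1,\qquad k\le2\log_T\big(q'(1+N^d|\beta|)\big)+2.
\end{equation}
Note that $2\log_TQ_1\le0.2065d$.

\begin{lem}\label{smooth}
If $\alpha=a/q+\beta$ has height $Q\le Q_1$ and no prime factor of $q$ exceeds $T$, then $S(\alpha)\ll Q^{-4}$.
\end{lem}

\begin{proof}
Put $\tau_0=N^d|\beta|$. If $q\le Z$ and $\tau_0\le Z$, apply Lemma \ref{dilate} with $k=0$.

If $q>Z$, then $q$ has a divisor $s\ge Z^{1/2}$ which is either prime or at most $Z$. In this case choose the $r_i$ by \eqref{kill} with $q'=q/s$. If instead $q\le Z<\tau_0$, let $k$ be least with $\tau_0(Z/P)^k\le Z$. Take $r_2=\cdots=r_k=1$, and choose $r_1\le P/Z$ so that $Z/2\le r_1\tau_0(Z/P)^k\le Z$.

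In both cases $k\le d/4$, and Lemma \ref{dilate} gives $|S(\alpha)|^{2^{k+1}}\ll Z^{-\kappa/(40d)}$. By \eqref{sizes}, $S(\alpha)\ll Q_1^{-4}$.
\end{proof}

\begin{lem}\label{except}
There is a set $\mathfrak E\subseteq\mathfrak M(Q_1)$ with $\meas\mathfrak E\le Q_1N^{-d}$ such that $S(\alpha)\ll N^{-d-1}$ for all $\alpha\notin\mathfrak E$.
\end{lem}

\begin{proof}
Let $k=\lceil0.9485d\rceil$ and $B=B_k$. Then
\begin{equation}\label{Bsize}
N^d=BT^kZ^k,\qquad B^2Z^{k+1}\le P^{0.103d}Z^{5d}\le P^{0.1031d}.
\end{equation}
Let $\mathfrak E$ be the set of $\alpha$ such that $\alpha r_1\cdots r_k$ does not lie in $[Z/(2B),Z/B]$ modulo $1$ for any $\mathbf r\in[T]^k$. For $\alpha\notin\mathfrak E$, Lemma \ref{dilate} with $s=1$ gives $|S(\alpha)|^{2^{k+1}}\ll Z^{-\kappa/(20d)}$. The required bound then follows from \eqref{sizes}.

Fix a smooth $\psi\ge0$ of integral $1$ supported on $[1/2,1]$, and put $U=B/Z$. For $\alpha\in\mathfrak E$, the periodization of $U\psi(Ux)$ vanishes at every $x=\alpha r_1\cdots r_k$. Its Fourier series has constant term $1$ and a negligible tail beyond $B$. So $|\Phi(\alpha)|\ge1/2$ on $\mathfrak E$, where
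$$\Phi(\alpha)=\sum_{0<|l|\le B}\widehat\psi(l/U)\,\EE_{\mathbf r\in[T]^k}\,e(\alpha lr_1\cdots r_k).$$
By Parseval's identity and the divisor bound, $\meas\mathfrak E\ll P^\eps BT^{-k}=P^\eps B^2Z^kN^{-d}$. This is acceptable by \eqref{Bsize}.

To locate $\mathfrak E$, group the variables as $lr_1\cdots r_{\lfloor k/2\rfloor}$ and the remaining product. These have ranges $X=BT^{\lfloor k/2\rfloor}$ and $Y=T^{\lceil k/2\rceil}$, both of which exceed $Q_0=B^2Z$. Dirichlet's theorem gives a reduced fraction $a/q$ with $q\le XY/Q_0$ and $|q\alpha-a|\le Q_0/(XY)$. Vinogradov's bilinear estimate \cite[Chapter 13]{IK} gives
$$\Phi(\alpha)\ll P^\eps B\Big(\frac1q+\frac1X+\frac1Y+\frac q{XY}\Big)^{1/2}.$$
Hence $q\le Q_0$ if $\alpha\in\mathfrak E$. The height is then at most $Q_0(1+Z^k)\le Q_1$.
\end{proof}

\subsection{A decomposition of tuples}

Fix an integer $1<q_2\le Q_1$ all of whose prime factors exceed $T$, and let $\mathcal R=\ZZ/q_2\ZZ$. In this subsection polynomials have $m$ variables and coefficients in $\mathcal R$. The \emph{length} of a finite abelian group is the number of prime factors of its order, counted with multiplicity. The length of $\mathcal R$ is at most $d$.

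For $Y\subseteq\Omega$ and $j\le J$, let $V_j(Y)$ be the group of functions $Y\to\mathcal R$ given by polynomials of degree at most $j$. Let $\ell_j(Y)\le dM\le2^d$ be its length. Let $\cl_j(Y)$ be the set of common zeros in $\Omega$ of the polynomials of degree at most $j$ which vanish on $Y$. Then $\ell_j(\cl_j(Y))=\ell_j(Y)$, whereas adding to $Y$ a point outside $\cl_j(Y)$ increases $\ell_j$.

Call $Y$ \emph{thick} if every non-zero element of $V_J(Y)$ is non-zero at more than $T^b$ points. The empty set is thick, and a union of thick sets is thick. So every $Y$ has a largest thick subset $Y^\circ$, which increases with $Y$. Put
$$j_2=J-1,\qquad j_1=j_2-\lceil\sqrt d\,\rceil,\qquad j_0=j_1-\lceil\sqrt d\,\rceil.$$

\begin{lem}\label{core}
For every $Y\subseteq\Omega$ we have
$$|Y\setminus Y^\circ|\ll T^b,\qquad\ell_{j_0}(Y^\circ)\le d^{-4}\ell_{j_1}(Y),\qquad\ell_{j_1}(Y^\circ)\le d^{-4}\ell_{j_2}(Y).$$
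\end{lem}

\begin{proof}
If $Y$ is not thick, delete the support of an offending function. This lowers $\ell_J$, so at most $2^d$ deletions leave a thick set. The first assertion follows.

For $p^{i+1}\mid q_2$, let $V_j^{p,i}$ be the space of functions $p^{-i}v\bmod p$, where $v\in V_j(Y^\circ)$ has all its values divisible by $p^i$. We extend these functions by zero to $\Omega$. Then $\ell_j(Y^\circ)=\sum_{p,i}\dim V_j^{p,i}$, and $(V_j^{p,i})^+\subseteq V_{j+1}^{p,i}$. The function $p^{-i}v\bmod p$ has the same support as $(q_2/p^{i+1})v\in V_j(Y^\circ)$, so Lemma \ref{expand} applies. Thus $\ell_{j+1}(Y^\circ)\ge(1+2^{-1000})\ell_j(Y^\circ)$ for $j<J$. Iterating $\lceil\sqrt d\,\rceil$ times proves the other assertions, since $d$ is large.
\end{proof}

Let $1\le K\le d^2M$. For a tuple $(\bt_1,\ldots,\bt_K)\in\Omega^K$, put $Y_i=\cl_{j_1}\{\bt_1,\ldots,\bt_{i-1}\}$. Call the tuple \emph{broad} if $\bt_i\notin Y_i^\circ$ for every $i$. We say that two tuples \emph{agree to degree $j$} if $\sum_i\Pi(\bt_i)=\sum_i\Pi(\bt_i')$ in $\mathcal R$ for all polynomials $\Pi$ of degree at most $j$.

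\begin{lem}\label{count}
The broad $K$-tuples can be divided into $O(1)$ types, so that in each type only $O(T^{(m+b+1)K})$ pairs agree to degree $J$.
\end{lem}

\begin{proof}
Take a broad tuple, and let $I_*=\{i:\bt_i\notin Y_i\}$. For $I\subseteq I_*$, consider the polynomials of degree at most $j_2$ which vanish together with their gradients at $\bt_i$ for all $i\in I$. Let $\mathcal D(I)$ be their set of common zeros in $\Omega$. This set increases with $I$. Each point imposes $m+1$ conditions over $\mathcal R$, so $\ell_{j_2}(\mathcal D(I))\le d^2K$.

Start with $I=I_*$. As long as some $i\in I$ has $\bt_i\in\mathcal D(I\setminus\{i\})$, remove the least such $i$, and call the set that remains $I_i$. Let $I_0$ be the final set. Call a removed index $i$ \emph{exceptional} if $\bt_i\in\mathcal D(I_i)^\circ$. The exceptional points all lie in $\mathcal D(I_*)^\circ$, and each lies outside the degree $j_1$ closure of the earlier points. By Lemma \ref{core}, their number is therefore at most
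$$\ell_{j_1}(\mathcal D(I_*)^\circ)\le K/d^2.$$
The type of the tuple records $I_*$, the sequence of removed indices, and which of them are exceptional.

We count the tuples of one type as follows. Choose freely the exceptional points and the points indexed by $I_0$. Next choose the other removed points, in the reverse order of removal; each lies in a known set $\mathcal D(I_i)\setminus\mathcal D(I_i)^\circ$. Finally choose the $\bt_i$ with $i\notin I_*$, in increasing order of $i$; each lies in a known set $Y_i\setminus Y_i^\circ$. By Lemma \ref{core} there are $O(T^{m|I_0|+(b+1)K})$ tuples.

Given such a tuple, we count the tuples $(\bt_i')$ of the same type which agree with it to degree $J$. Choose the $\bt_i'$ with $i\notin I_0$, in at most $T^{m(K-|I_0|)}$ ways. The sums $\sum_{i\in I_0}\Pi(\bt_i')$, for monomials $\Pi$ of degree at most $J$, are then prescribed. It suffices to show that this system leaves $O(1)$ possibilities for each $\bt_i'$ with $i\in I_0$.

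By the definition of $I_0$, there is a polynomial $\Pi$ of degree at most $j_2$ which vanishes with its gradient at the other points indexed by $I_0$, while $\Pi(\bt_i')\not\equiv0\pmod{p^\nu}$ for some $p^\nu\,\|\,q_2$. Let $(\bv_{i'})_{i'\in I_0}$ lie in the kernel of the Jacobian of our system modulo $p^\nu$. Testing against $\Pi(\bt)(t_j-t_{i,j}')$, which has degree at most $J$, gives $\Pi(\bt_i')v_{i,j}\equiv0\pmod{p^\nu}$. So $p\mid v_{i,j}$ for every $j$. By Lemma \ref{isolated}, for each of the at most $d$ choices of $p$ there are $O(1)$ possibilities for $\bt_i'$ modulo $p$. Since $p>T$, this residue determines $\bt_i'$.
\end{proof}

For $\phi:\Omega\to\mathbb C$ and $Y\subseteq\Omega$, write $\phi(Y)=\sum_{\bt\in Y}\phi(\bt)$. For $\mathcal C\subseteq\Omega^K$, write
$$\phi[\mathcal C]=\sum_{(\bt_1,\ldots,\bt_K)\in\mathcal C}\phi(\bt_1)\cdots\phi(\bt_K).$$

\begin{lem}\label{decomp}
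For each $1\le K\le d^2M$ there is a family $\mathcal F_K$ of $O(T^K)$ subsets of $\Omega^K$ with the following properties.

\textup{(i)} In each $\mathcal C\in\mathcal F_K$, all pairs agree to degree $j_0$, and only $O(T^{(m+b+1)K})$ pairs agree to degree $J$.

\textup{(ii)} Uniformly for all $\phi:\Omega\to\mathbb C$, we have
$|\phi(\Omega)|\ll\sum_K\big(\sum_{\mathcal C\in\mathcal F_K}|\phi[\mathcal C]|\big)^{1/K}$.
\end{lem}

\begin{proof}
Call $X\subseteq\Omega$ closed if $X=\cl_{j_0}(X)$. Let $X$ be closed and non-empty, and put $\ell=\ell_{j_0}(X)$ and $K=d\ell$. For $i\le K$ and $\bt_1,\ldots,\bt_{i-1}\in X$, put $X_i=\cl_{j_0}(Y_i^\circ)\subseteq X$. By Lemma \ref{core},
$$\ell_{j_0}(X_i)\le d^{-4}\ell_{j_1}(Y_i)\le d^{-3}K<\ell,$$
so $X_i\ne X$. Let $\mathcal T(X)$ be the set of $K$-tuples with $\bt_i\in X\setminus X_i$ for all $i$. These tuples are broad. Partition $\mathcal T(X)$ according to the chain $X_1\subseteq\cdots\subseteq X_K$, the type in Lemma \ref{count}, and the homomorphism $V_{j_0}(X)\to\mathcal R$ given by $v\mapsto\sum_iv(\bt_i)$. Let $\mathcal F_K$ list all the parts arising from all $X$ with $d\ell_{j_0}(X)=K$. Then (i) holds.

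A chain of closed sets $X_1\subseteq\cdots\subseteq X_K\subseteq X$ consists of the closures of initial segments of a single sequence of at most $\ell$ points. So there are $O(T^{m\ell})$ chains, including the choice of $X$. For each of them there are at most $q_2^\ell\le T^{d\ell/2}$ homomorphisms. Hence $|\mathcal F_K|\ll T^K$.

For (ii), assume that $\phi(\Omega)\ne0$, and choose a closed set $X$ maximizing $2^{-\ell_{j_0}(X)}|\phi(X)|$. Then $|\phi(\Omega)|\ll|\phi(X)|$. Every proper closed subset $X'$ of $X$ has smaller length, so $|\phi(X')|\le|\phi(X)|/2$. In particular $|\phi(X\setminus X_i)|\ge|\phi(X)|/2$. The set $X_i$ depends only on $\bt_1,\ldots,\bt_{i-1}$. Summing over $\bt_K,\ldots,\bt_1$ in that order therefore gives the identity
$$1=\sum_{(\bt_1,\ldots,\bt_K)\in\mathcal T(X)}\ \prod_{i=1}^K\frac{\phi(\bt_i)}{\phi(X\setminus X_i)}.$$
The denominators are constant on each part of our partition. Thus $(|\phi(X)|/2)^K\le\sum_{\mathcal C\in\mathcal F_K}|\phi[\mathcal C]|$, which proves (ii).
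\end{proof}

\subsection{Denominators with a large prime factor}

We recall Weyl's inequality combined with Davenport's shrinking lemma \cite[Lemmas 2.1--2.4]{B}. Let $\varphi$ be a real polynomial in $n$ variables of degree at most $D$, where $2\le D\le d$, and let $W$ be as in \eqref{vdc}. Then, uniformly in $\varphi$,
\begin{equation}\label{weyl}
\Big|P^{-n}\sum_\y W(\y/P)e(\varphi(\y))\Big|^{2^{D-1}}\ll P^\eps\,\EE_{|\bu_1|,\ldots,|\bu_{D-1}|\le Z}\,\mathbf1\Big(\|\nabla\partial_{\bu_1}\cdots\partial_{\bu_{D-1}}\varphi\|<\frac{Z^{D-1}}{P^D}\Big).
\end{equation}
The cited lemmas concern boxes, and the weight $W$ is inserted by partial summation.

\begin{lem}\label{rough}
If $\alpha=a/q+\beta$ has height at most $Q_1$ and some prime factor of $q$ exceeds $T$, then $S(\alpha)\ll(PQ_1)^{-1}$.
\end{lem}

\begin{proof}
Write $q=q_1q_2$, where the prime factors of $q_1$ are at most $T$ and those of $q_2$ exceed $T$. With $L$ as in Lemma \ref{rank}(ii), put
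$$\phi_{\y,\z}(\bt)=\lambda_1(\y+L\bt)\,e\big(\alpha f((\y+L\bt)\circ\z)\big).$$
Averaging over the translations $\y\mapsto\y+L\bt$ gives $S(\alpha)\ll T^{-m}\EE_{\y,\z}|\phi_{\y,\z}(\Omega)|$, where $|\y|\le2P$ and $\z\in[Z]^n$. We shall prove that
\begin{equation}\label{second}
\EE_{\y,\z}|\phi_{\y,\z}[\mathcal C]|^2\ll T^{(m+b+1)K}\qquad(\mathcal C\in\mathcal F_K).
\end{equation}
Lemma \ref{decomp} and Jensen's inequality then give $S(\alpha)\ll T^{-(m-b-3)/2}$. This suffices, since
$$\tfrac12(1-2\eta)(m-b-3)\ge0.1034d-3\ge0.1032d+1.$$

Expand the square in \eqref{second}. The pairs which agree to degree $J$ are acceptable by Lemma \ref{decomp}(i). It remains to show that the contribution $\mathcal E$ of any other pair $(\bt_i),(\bt_i')$ is $O(P^{-mK})$. For such a pair put
$$\theta_l(\boldsymbol\xi)=\sum_{i=1}^K\big((\boldsymbol\xi\cdot\bt_i)^l-(\boldsymbol\xi\cdot\bt_i')^l\big),$$
and let $l$ be least with $\theta_l\not\equiv0\pmod{q_2}$. Since $d!$ is invertible modulo $q_2$, we have $j_0<l\le J$.

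Choose $r_1,\ldots,r_k$ by \eqref{kill} with $q'=q_1$, and put $D=d-l-k$. Since $d-l\ge m$ and $k+\log_Tq_2\le0.2065d+2$, we have
\begin{equation}\label{room}
D-1\ge\log_Tq_2>1.
\end{equation}
The $2K$ weights in $\mathcal E$ depend only on $\y$, so \eqref{vdc} applies with their product as $A$. The phase on its right side is $\alpha\Delta H_\w$, where
$$H_\w(\y)=\sum_{i=1}^K\big(g_\w(\y+L\bt_i)-g_\w(\y+L\bt_i')\big)=\sum_{j=0}^d\frac1{j!}\,\theta_j(\partial_L)g_\w(\y).$$
The polynomial $\beta\Delta H_\w(P\bu)$ in $\bu$ has coefficients $O(q_1|\beta|B_k)=O(1)$, so its exponential can be absorbed into $W$. The remaining phase is $a/q_2$ times the integral polynomial $\Delta H_\w/q_1$. Modulo $q_2$, this polynomial has degree at most $D$ in $\y$, and its part of degree $D$ is
$$(l!)^{-1}\partial_{\h_1}\cdots\partial_{\h_k}\theta_l(\partial_L)G_\w.$$

Apply \eqref{weyl}, writing $\h_{k+1},\ldots,\h_{d-l-1}$ for the new variables. By \eqref{room} we have $Z^{D-1}/P^D<1/q_2$. Hence the condition in \eqref{weyl} forces \eqref{theta} to hold modulo $q_2$ with $\theta=\theta_l$. Choose $p^\nu\,\|\,q_2$ with $\theta_l\not\equiv0\pmod{p^\nu}$, and divide $\theta_l$ by the largest possible power of $p$. We obtain \eqref{theta} over $\FF_p$ for a non-zero form. By Lemma \ref{rank}(ii), this holds for a proportion $O(Z^{-\kappa+M})$ of the $(\w,\h)$. H\"older's inequality now gives
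$$|\mathcal E|^{2^{d-l}}\ll P^\eps Z^{-\kappa+M}\ll P^{-\eta\kappa/2}.$$
Finally, $2^{d-l}mK\le2^{m+2\sqrt d+2}d^3M\le2^{0.947d}\le\eta\kappa/2$ by \eqref{sizes}. Thus $\mathcal E\ll P^{-mK}$.
\end{proof}

\begin{prop}\label{minorprop}
For $1\le Q\le P$ we have $\int_{\mathfrak m(Q)}|S(\alpha)|\,d\alpha\ll Q^{-1}N^{-d}$.
\end{prop}

\begin{proof}
By Lemma \ref{except}, the complement of $\mathfrak E$ contributes $O(N^{-d-1})$, and each point of $\mathfrak E\cap\mathfrak m(Q)$ has a representation with height in $(Q,Q_1]$. The points covered by Lemma \ref{rough} contribute $\ll(PQ_1)^{-1}\meas\mathfrak E\le P^{-1}N^{-d}$. By Lemma \ref{smooth}, the other points with height in $(Q',2Q']$ contribute $O(Q'^{-2}N^{-d})$. Sum over dyadic $Q'\ge Q$.
\end{proof}

\section{The major arcs estimate}\label{major}

For $\gcd(a,q)=1$ and real $\tau$, put
$$\mathcal S_{a,q}=\EE_{\x\in((\ZZ/q\ZZ)^\times)^n}\,e(af(\x)/q),\qquad \mathcal I(\tau)=\int_{[0,1]^{2n}}e(\tau F(\bu\circ\bv))\,d\bu\,d\bv.$$
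The uniformity in Lemma \ref{smooth} lets us bound both. First fix $\alpha=a/q$, let $\lambda_1$ and $\lambda_2$ indicate that every coordinate is coprime to $q$, and let $N\to\infty$. Then $S(\alpha)$ tends to $\mathcal S_{a,q}\prod_{p\mid q}(1-1/p)^{2n}$. Next take both weights equal to $1$ on their boxes, and $\alpha=\tau N^{-d}$. Then $S(\alpha)$ tends to $\mathcal I(\tau)$. We conclude that
\begin{equation}\label{decay}
\mathcal S_{a,q}\ll q^{-7/2},\qquad\mathcal I(\tau)\ll(1+|\tau|)^{-4}.
\end{equation}
So the singular series and the singular integral,
$$\mathfrak S=\sum_{q\ge1}\ \sum_{\substack{a\bmod q\\\gcd(a,q)=1}}\mathcal S_{a,q}\qquad\text{and}\qquad\mathfrak I=\int_\RR\mathcal I(\tau)\,d\tau,$$
converge absolutely. Moreover, the range $q(1+|\tau|)>Q$ contributes $O(Q^{-1})$ to their product.

From now on, let $\lambda_1$ and $\lambda_2$ be the restrictions of $\Lambda^*/(\log N)^n$ to $[P]^n$ and $[Z]^n$.

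\begin{prop}\label{majorprop}
Let $c>0$ and $Q=(\log N)^{c+2n}$. Then
$$(\log N)^{2n}\int_{\mathfrak M(Q)}S(\alpha)\,d\alpha=N^{-d}\big(\mathfrak S\mathfrak I+O(Q^{-1})\big).$$
\end{prop}

\begin{proof}
The arcs of $\mathfrak M(Q)$ are disjoint. Both $P$ and $Z$ are fixed powers of $N$, so we may apply the Siegel--Walfisz theorem and partial summation in each of the $2n$ variables. On $\mathfrak M(Q)$ this gives
$$(\log N)^{2n}S(a/q+\beta)=\mathcal S_{a,q}\,\mathcal I(N^d\beta)+O(Q^{-3}).$$
Here we have used that $\beta(f-F)(\y\circ\z)\ll Q/N$, and that a product of two independent uniform units modulo $q$ is a uniform unit. Integrate, and complete the sum and the integral using \eqref{decay}.
\end{proof}

\subsection{The local factors}

Assume the local hypotheses of Theorem \ref{asymp}. By the Chinese remainder theorem and orthogonality, $\mathfrak S$ is the absolutely convergent product of the numbers
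$$\mu(p)=\lim_{\nu\to\infty}p^\nu\,\EE_{\x\in((\ZZ/p^\nu\ZZ)^\times)^n}\,\mathbf1\big(p^\nu\mid f(\x)\big).$$
Hensel's lemma, applied at a non-singular zero in $(\ZZ_p^\times)^n$, gives $\mu(p)>0$. Hence $\mathfrak S>0$.

Since $\mathcal I$ is integrable, the distribution of $F(\bu\circ\bv)$ on $[0,1]^{2n}$ has a continuous density, whose value at $0$ is $\mathfrak I$. If $\boldsymbol\xi\in(0,1)^n$ is a non-singular zero of $F$, then $\bu=\boldsymbol\xi$, $\bv=(1/2,\ldots,1/2)$ is a non-singular zero of $F(\bu\circ\bv)$. By the implicit function theorem, the set where $|F(\bu\circ\bv)|\le\lambda$ has measure $\gg\lambda$ for small $\lambda$. Hence $\mathfrak I>0$.

Theorem \ref{asymp}, with $\sigma_f=\mathfrak S\mathfrak I$, now follows from Propositions \ref{minorprop} and \ref{majorprop} and the identity
$$\mathcal N(f;N)=N^n(\log N)^{2n}\int_0^1S(\alpha)\,d\alpha.$$

\section{Proof of Theorem \ref{new}}\label{final}

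Let $d\ge d_0$, and apply Theorem \ref{asymp} with $f=F$ and $\delta=10^{-5}$. By $(\star)$ we have $\mathcal N(F;N)\gg N^{n-d}$. Each pair $(\y,\z)$ counted has weight at most $(\log N)^{2n}$ and gives a semiprime solution $\y\circ\z\in[N]^n$. Each solution arises from at most $2^n$ pairs. So \eqref{main} has
$$\gg N^{n-d}(\log N)^{-2n}$$
semiprime solutions in $[N]^n$. This tends to infinity, because $n\ge1.93^d>d$. The finitely many degrees $1<d<d_0$ are covered by Theorem \ref{old} once $C$ is large enough. \qed

\begin{thebibliography}{99}

\bibitem{B} B. J. Birch, \textit{Forms in many variables}. Proc. Roy. Soc. Ser. A 265 (1962), 245--263.

\bibitem{BG} J. Bourgain and L. Guth, \textit{Bounds on oscillatory integral operators based on multilinear estimates}. Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem{CM} B. Cook and \'A. Magyar, \textit{Diophantine equations in the primes}. Invent. Math. 198 (2014), 701--737.

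\bibitem{DW} Y. Diao and L. Wurzinger, \textit{Forms and polynomial covers in many variables}. arXiv:2611.33114.

\bibitem{DY} Y. Diao and S. Yamagishi, \textit{Prime points on smooth hypersurfaces}. arXiv:2610.09735.

\bibitem{H} G. Hermann, \textit{Die Frage der endlich vielen Schritte in der Theorie der Polynomideale}. Math. Ann. 95 (1926), 736--788.

\bibitem{IK} H. Iwaniec and E. Kowalski, \textit{Analytic number theory}. Amer. Math. Soc., Providence, RI, 2004.

\bibitem{K} N. M. Katz, \textit{Estimates for ``singular'' exponential sums}. Int. Math. Res. Not. (1999), no. 16, 875--899.

\bibitem{LZ} J. Liu and L. Zhao, \textit{On forms in prime variables}. arXiv:2105.12956.

\bibitem{MT} \'A. Magyar and T. Titichetrakun, \textit{Almost prime solutions to diophantine systems of high rank}. Int. J. Number Theory 13 (2017), 1491--1514.

\bibitem{NW} Z. Nie and A. Y. Wang, \textit{Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry}. J. Combin. Theory Ser. A 134 (2015), 196--220.

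\bibitem{SS} D. Schindler and E. Sofos, \textit{Sarnak's saturation problem for complete intersections}. Mathematika 65 (2019), 1--56.

\bibitem{Y} S. Yamagishi, \textit{Diophantine equations in semiprimes}. Discrete Analysis 2019:17.

\bibitem{Y2} S. Yamagishi, \textit{Diophantine equations in primes: density of prime points on affine hypersurfaces}. arXiv:2105.12435.

\end{thebibliography}
\end{document}
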